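\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathcal N}
\newcommand{\e}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Discrete Schr\"odinger operators with large $\ell^s$ potentials]{Absence of Embedded Eigenvalues and Uniform Resolvent Estimates for Discrete Schr\"odinger Operators with Large $\ell^s$ Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H=H_0+V$, where $H_0$ is the discrete Laplacian on $\Z^d$. For $d\geq5$ and every real $V\in\ell^{(d+2)/3}(\Z^d)$, we prove that the spectrum of $H$ is purely absolutely continuous in the whole open band $(0,4d)$, including the interior thresholds. No smallness and no pointwise rate of decay are assumed. The resolvent of $H$ satisfies the sharp $\ell^p$-to-$\ell^{p'}$ estimate of the free resolvent locally uniformly in the band, and the wave operators are asymptotically complete. The exponent is optimal: for $s>(d+2)/3$, real potentials of arbitrarily small $\ell^s$ norm produce embedded eigenvalues. This is the lattice counterpart of the theorems of Koch--Tataru and Ionescu--Schlag. For $d=3,4$ the same conclusions hold for $s<d/2$ and fail for $s>d/2$. The proof combines one-sided inverses of the lattice symbol, a local maximum principle derived from Carleman estimates, and an ultrahyperbolic inequality at the thresholds.
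\end{abstract}

\maketitle

\section{Introduction}

On $\R^d$, uniform resolvent estimates lead to a complete description of the positive spectrum of $-\Delta+V$ for potentials in Lebesgue spaces. The starting point is the inequality of Kenig, Ruiz, and Sogge \cite{KRS}. For real $V\in L^{(d+1)/2}(\R^d)$, Ionescu and Schlag \cite{IS} proved the limiting absorption principle and asymptotic completeness. Koch and Tataru \cite{KT} proved that there are no positive eigenvalues. An example of Ionescu and Jerison \cite{IJ} shows that the exponent $(d+1)/2$ cannot be increased.

On $\Z^d$, the free estimates were developed by Korotyaev and M{\o}ller \cite{KM}, Tadano and Taira \cite{TT}, and Taira \cite{Ta}. For $d\geq5$, Chen \cite{Ch} recently showed that the free resolvent is uniformly bounded from $\ell^p$ to $\ell^{p'}$ exactly when $p\leq2(d+2)/(d+5)$. It follows that $H_0+V$ is unitarily equivalent to $H_0$ if $V$ is real and \emph{small} in $\ell^{(d+2)/3}$. Completeness of the wave operators for some classes of large $\ell^s$ potentials is proved in \cite{KM,Ta2}, and for $d=3$ by Cuenin and Schippa \cite{CS}.

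For large potentials, the obstacle to uniform estimates is the possible presence of embedded eigenvalues and threshold resonances. Isozaki and Morioka \cite{IM} excluded eigenvalues in the open band for finitely supported $V$. Ando, Isozaki, and Morioka \cite{AIM} treated exponentially decaying $V$. Ganguly and Liu \cite{GL} recently found the critical powers of pointwise decay on $\Z^2$. All of these results require a pointwise rate of decay, which an $\ell^s$ potential need not have.

The present paper removes the smallness assumption throughout the open band, at the optimal exponent when $d\geq5$. There are three difficulties that do not occur for $-\Delta$ at positive energy. The Fermi surfaces have flat points. At the interior thresholds they have conical singularities. Finally, there is no rotational or conformal symmetry to supply Carleman weights of arbitrarily large slope.

\subsection*{Main results}

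Let $d\geq3$ and
\[
H_0u(x)=\sum_{|y-x|=1}\bigl(u(x)-u(y)\bigr),\qquad H=H_0+V,\qquad R_0(z)=(H_0-z)^{-1}.
\]
The spectrum of $H_0$ is $[0,4d]$, and its thresholds are $0,4,\dots,4d$. Put
\[
s_d=\min\Bigl\{\frac d2,\frac{2d+5}6\Bigr\}.
\]
For $1\leq s<s_d$, define the exponent $p$ and the set of energies $\Lambda_s$ by
\[
\frac1p=\frac12+\frac1{2s},\qquad
\Lambda_s=\begin{cases}(0,4d),&s\leq(d+2)/3,\\ (0,4d)\setminus\{2d\},&s>(d+2)/3.\end{cases}
\]
The principal case is $d\geq5$ and $s=(d+2)/3$. Then $p=2(d+2)/(d+5)$ and $\Lambda_s$ is the whole open band. For $d=3,4$, the set $\Lambda_s$ is the whole open band for every $s<d/2$.

\begin{theorem}[Absence of embedded eigenvalues]\label{thm:eig}
Let $d\geq3$ and $1\leq s<s_d$. If $V\in\ell^s(\Z^d)$, possibly complex-valued, then $H$ has no eigenvalue in $\Lambda_s$.
\end{theorem}

\begin{theorem}[Uniform resolvent estimates]\label{thm:res}
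Let $d\geq3$ and $1\leq s<s_d$, and let $V\in\ell^s(\Z^d)$ be real. For every compact $I\subset\Lambda_s$,
\[
\sup_{\Re z\in I,\ \Im z\neq0}\|(H-z)^{-1}\|_{\mathcal B(\ell^p,\ell^{p'})}<\infty.
\]
\end{theorem}

The set $I$ may contain interior thresholds, and no spectral assumption is made on $H$.

\begin{theorem}[Necessary conditions]\label{thm:sharp}
Let $d\geq3$, and let $(\lambda,a)$ be one of the pairs
\[
\Bigl(2d,\frac{d+2}3\Bigr),\qquad\Bigl(2d-1,\frac{2d+5}6\Bigr),\qquad\Bigl(4j,\frac d2\Bigr),\quad 1\leq j\leq d-1.
\]
For every $s>a$ there are real potentials of arbitrarily small $\ell^s$ norm for which $\lambda$ is an eigenvalue of $H$. Consequently, for $d\geq5$, eigenvalues in $(0,4d)$ are absent for all real $V\in\ell^s$ if and only if $s\leq(d+2)/3$.
\end{theorem}

\begin{remark}
Theorems~\ref{thm:eig} and \ref{thm:res} fail for $s>s_d$. We do not treat $s=s_d$, so the endpoint $s=d/2$ remains open for $d=3,4$. The edges $0$ and $4d$ must be excluded, since finitely supported potentials can create eigenvalues there \cite{GL}.
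\end{remark}

\subsection*{Proof strategy and organization}

Both positive results reduce to a uniqueness theorem for solutions with no flux at infinity. Following the scheme of Froese and Herbst \cite{FH}, we improve the decay of such a solution until it must vanish.

First, the absence of flux allows us to replace the resolvent by inverses whose kernels are concentrated in half-spaces. At the central energy $2d$ there is an exactly one-sided inverse, and uniqueness follows at once. This is related to the half-space argument of \cite{KRS} and the forward iteration of \cite{GL}. At other energies, the directions $e_j$ and $e_j\pm e_k$ give approximately one-sided inverses, even at the singular points of the Fermi surface. They yield decay faster than every power.

Next we prove a local maximum principle for $e^\varphi u$ when $\varphi$ is pseudoconvex in the sense of H\"ormander \cite{Ho}. As in \cite{KT}, an $L^2$ Carleman estimate is combined with restriction-type bounds at the scale on which $\varphi$ is almost linear. Our norms are weighted by the group velocity, which makes the estimate uniform near critical points. For the weights $|x|^m$, pseudoconvexity fails at a threshold in a small set of frequencies. We control that set by an ultrahyperbolic inequality and reach exponential decay.

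Finally, Herbst and Skibsted \cite{HS} showed, for elliptic operators on $\R^d$, that the boundary of the convex set of exponential decay rates satisfies an algebraic condition. We use this idea only at the vertices of a cube, where the corresponding lattice equations have no solution.

Section~\ref{sec:app} gives the applications, and Section~\ref{sec:red} reduces the main theorems to uniqueness. Section~\ref{sec:one} constructs the one-sided inverses. Sections~\ref{sec:lin} and \ref{sec:max} prove the maximum principle, and Sections~\ref{sec:thr} and \ref{sec:exp} apply it. Section~\ref{sec:sharp} contains the counterexamples.

\section{Applications}\label{sec:app}

\begin{proposition}[Spectral type, smoothing, and scattering]
Let $V$ be as in Theorem~\ref{thm:res}.
\begin{enumerate}
\item The spectrum of $H$ in $\Lambda_s$ is purely absolutely continuous, and $H$ has no singular continuous spectrum.
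\item For every compact interval $I\subset\Lambda_s$ and every $W\in\ell^{2s}$,
\[
\int_\R\|We^{-itH}\one_I(H)f\|_2^2\,dt\leq C_{I,V}\|W\|_{2s}^2\|f\|_2^2.
\]
\item The strong limits of $e^{itH}e^{-itH_0}$ as $t\to\pm\infty$ exist and map $\ell^2$ unitarily onto the range of $\one_{\Lambda_s}(H)$.
\end{enumerate}
In particular, if $d\geq5$ and $V\in\ell^{(d+2)/3}$, the part of $H$ in $(0,4d)$ is unitarily equivalent to $H_0$.
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:res}, the spectral measure of each finitely supported vector has a locally bounded density in $\Lambda_s$. Since $V$ is compact, the spectrum outside $\Lambda_s$ is countable. This proves (1).

By H\"older's inequality, $\|W(H-z)^{-1}\overline W\|\leq C\|W\|_{2s}^2$ for $\Re z\in I$. Kato's criterion \cite[Theorem XIII.30]{RS} gives (2). Thus both factors of $V=(\operatorname{sgn}V)|V|^{1/2}\cdot|V|^{1/2}$ are $H$-smooth and $H_0$-smooth on $I$. By \cite[Theorem XIII.31]{RS}, the wave operators exist on $\operatorname{Ran}\one_I(H_0)$ and map it onto $\operatorname{Ran}\one_I(H)$. Exhausting $\Lambda_s$ proves (3).
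\end{proof}

\section{Resolvent reductions}\label{sec:red}

We use $\T^d=(\R/2\pi\Z)^d$ with normalized measure, and $\widehat f(\xi)=\sum_xf(x)e^{-ix\cdot\xi}$. Write $\lambda=2d-2E$, where $|E|<d$, and set
\[
h(\xi)=\sum_{j=1}^d\cos\xi_j-E,\qquad P=h(D),\qquad\text{so that}\quad H_0-\lambda=-2P.
\]
Let $\e=(1,\dots,1)$ and $\sin\xi=(\sin\xi_1,\dots,\sin\xi_d)$. Let $[m]_s$ denote the norm of $m(D):\ell^p\to\ell^{p'}$. Plancherel's theorem and Cauchy--Schwarz show that $|m_1|\leq m_2$ implies
\begin{equation}\label{eq:dom}
[m_1]_s\leq[m_2]_s=\|m_2^{1/2}(D)\|_{\mathcal B(\ell^p,\ell^2)}^2=\|m_2^{1/2}(D)\|_{\mathcal B(\ell^2,\ell^{p'})}^2.
\end{equation}

We need a free estimate that is stable under changes of the hopping coefficients. As in \cite{Ch}, it follows from H\"older's inequality for products of one-dimensional integrals.

\begin{lemma}[Anisotropic free estimate]\label{lem:free}
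Let $1\leq s<s_d$ and $A(\xi)=\sum_ja_j\cos\xi_j-E$. Then $[(A-i\eps)^{-1}]_s\leq C$ for $0<|\eps|\leq1$. The bound is uniform for $a_j$ in a compact subset of $(0,\infty)$ and $E$ in a compact subset of $\R\setminus\{0\}$.
\end{lemma}

\begin{proof}
We may take $\eps>0$. Choose $\chi\in C^\infty(\T)$ equal to one near $\pm\pi/2$, with support so small that $|A|\geq|E|/2$ on the support of $\prod_j\chi(\xi_j)$. Then
\[
1=\prod_j\chi(\xi_j)+\sum_k(1-\chi(\xi_k))\prod_{j<k}\chi(\xi_j).
\]
The first term contributes a uniformly smooth multiplier, and smooth multipliers are bounded on $\ell^p$. Since $(A-i\eps)^{-1}=i\int_0^\infty e^{-itA-\eps t}dt$, it remains to sum over dyadic $T\geq2$ the multipliers
\[
K_T=(1-\chi(\xi_k))\int_T^{2T}e^{-itA-\eps t}\,dt.
\]
Their $\ell^2$ operator norms are $O(T)$.

For fixed $t$, the kernel is a product of one-dimensional integrals. The $k$-th factor is $O(t^{-1/2})$ by van der Corput's lemma. The other factors have modulus $|J_{x_j}(a_jt)|$. The classical uniform bound for Bessel functions \cite[Chapter 11]{Ol},
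\[
|J_n(t)|\leq Ct^{-1/4}\bigl(t^{1/3}+\bigl|t-|n|\bigr|\bigr)^{-1/4},\qquad t\geq1,
\]
gives
\[
\int_T^{2T}|J_n(a_jt)|^{d-1}dt\leq C\bigl(T^{1-(d-1)/2}+T^{-(d-2)/3}\bigr)\log T.
\]
By H\"older's inequality, the kernel of $K_T(D)$ is $O(T^{1-s_d}\log T)$. Interpolation yields $[K_T]_s\leq CT^{1-s_d/s}\log T$, which is summable.
\end{proof}

The resolvent $R_0(z)$ is bounded from $\ell^p$ to $\ell^{p'}$ uniformly in $z\notin\R$ in the following cases: $d\geq5$ and $p\leq2(d+2)/(d+5)$; $d=4$ and $p<4/3$ \cite[Theorem 1.2]{Ch}; $d=3$ and $p\leq6/5$ \cite[Theorem 1.1]{Ta}. Together with Lemma~\ref{lem:free}, this gives
\begin{equation}\label{eq:free}
\sup_{\Re z\in I,\ \Im z\neq0}\|R_0(z)\|_{\mathcal B(\ell^p,\ell^{p'})}<\infty\qquad\text{for compact }I\subset\Lambda_s.
\end{equation}
Each matrix element of $e^{-itH_0}$ is $O(|t|^{-d/2})$. Hence each matrix element of $R_0(z)$ is continuous up to the real axis from either side. It follows that, for $\lambda\in\Lambda_s$ and $f\in\ell^p$, the functions $(P\mp i\eps)^{-1}f$ converge pointwise, and weak-$*$ in $\ell^{p'}$, as $\eps\downarrow0$.

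Call $f\in\ell^p$ \emph{nonradiating} if
\[
\lim_{\eps\downarrow0}\eps\|(P-i\eps)^{-1}f\|_2^2=0.
\]
Its \emph{associated solution} is $u=\lim_{\eps\downarrow0}(P-i\eps)^{-1}f$. Thus $u\in\ell^{p'}$ and $Pu=f$.

Suppose that $\chi\in C^\infty(\T^d)$ and that measurable functions $G_\eps$ satisfy
\begin{equation}\label{eq:G}
\Bigl|G_\eps-\frac{\chi}{h-i\eps}\Bigr|\leq\frac{C\eps}{h^2+\eps^2}.
\end{equation}
The right side is $C\Im(h-i\eps)^{-1}$. Therefore \eqref{eq:dom} and \eqref{eq:free} give, for nonradiating $f$,
\begin{equation}\label{eq:Glim}
\sup_{0<\eps\leq1}[G_\eps]_s<\infty,\qquad G_\eps(D)f\to\chi(D)u\quad\text{pointwise}.
\end{equation}
In particular, $(P+i\eps)^{-1}f\to u$ as well.

\begin{theorem}[Uniqueness]\label{thm:uniq}
Let $1\leq s<s_d$, $\lambda\in\Lambda_s$, and $V\in\ell^s$. If $f\in\ell^p$ is nonradiating and its associated solution satisfies $|f|\leq|V||u|$, then $u=0$.
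\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:eig} and \ref{thm:res}, assuming Theorem~\ref{thm:uniq}]
Suppose that $Hu=\lambda u$ with $u\in\ell^2\subset\ell^{p'}$. Then $f=Pu=Vu/2\in\ell^p$, and $(P-i\eps)^{-1}f\to u$ in $\ell^2$. Hence $f$ is nonradiating and $u=0$.

Now let $V$ be real. Put $W=|V|^{1/2}$, $W'=(\operatorname{sgn}V)W$, and $K(z)=WR_0(z)W'$. Approximate $W$ in $\ell^{2s}$ by finitely supported functions. By \eqref{eq:free}, $K(z)$ is compact and extends continuously in norm to each of the sets $\{\Re z\in I,\ 0\leq\pm\Im z\leq1\}$. For nonreal $z$, the operator $1+K(z)$ is invertible because $H$ is self-adjoint.

Suppose that $g+K(\lambda\pm i0)g=0$. Set $f_0=W'g$ and $u=R_0(\lambda\pm i0)f_0$. Then $g=-Wu$ and $f_0=-Vu$, so
\[
\eps\|R_0(\lambda\pm i\eps)f_0\|_2^2=|\Im\langle R_0(\lambda\pm i\eps)f_0,f_0\rangle|\longrightarrow\Bigl|\Im\sum V|u|^2\Bigr|=0.
\]
Theorem~\ref{thm:uniq}, applied to $f=-f_0/2$, gives $u=0$, hence $g=0$. By the Fredholm alternative and continuity, $(1+K(z))^{-1}$ is uniformly bounded. The identity
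\[
(H-z)^{-1}=R_0(z)-R_0(z)W'(1+K(z))^{-1}WR_0(z)
\]
proves the estimate for $|\Im z|\leq1$. For $|\Im z|\geq1$ it follows from the $\ell^2$ bound.
\end{proof}

In Sections~\ref{sec:one}--\ref{sec:exp}, $u$, $f$, and $V$ are as in Theorem~\ref{thm:uniq}. It suffices to prove that
\begin{equation}\label{eq:super}
e^{a|x|}u\in\ell^\infty\qquad\text{for every }a>0.
\end{equation}
Indeed, $|h(\xi+i\tau e_1)|\geq\sinh\tau-2d$. Thus \eqref{eq:super} implies
\[
(\sinh\tau-2d)\|e^{\tau x_1}u\|_2\leq\|e^{\tau x_1}Pu\|_2\leq\|V\|_\infty\|e^{\tau x_1}u\|_2<\infty,
\]
and a large $\tau$ forces $u=0$.

\section{One-sided inverses}\label{sec:one}

\begin{proposition}[The central energy]\label{prop:center}
Theorem~\ref{thm:uniq} holds when $E=0$.
\end{proposition}

\begin{proof}
Write $Z(\xi)=\sum_je^{i\xi_j}=|Z|e^{i\theta}$, so that $h=|Z|\cos\theta$. Define, almost everywhere,
\[
G_\eps=\frac1{h+\eps e^{-i\theta}}=\frac{e^{i\theta}}{\eps+\frac12|Z|(1+e^{2i\theta})}.
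\]
We have $|h+\eps e^{-i\theta}|^2=(|Z|+\eps)^2\cos^2\theta+\eps^2\sin^2\theta\geq h^2+\eps^2$. Hence \eqref{eq:G} holds with $\chi=1$.

The translation $\xi\mapsto\xi+t\e$ fixes $|Z|$ and adds $t$ to $\theta$. The second formula for $G_\eps$ shows that $t\mapsto G_\eps(\xi+t\e)$ has only positive frequencies. Therefore $G_\eps(D)f(y)$ depends only on the values $f(x)$ with $\e\cdot x>\e\cdot y$. By \eqref{eq:Glim} and Fatou's lemma,
\[
\|u\|_{\ell^{p'}(\e\cdot x>R)}\leq C\|f\|_{\ell^p(\e\cdot x>R)}\leq C\|V\|_{\ell^s(\e\cdot x>R)}\|u\|_{\ell^{p'}(\e\cdot x>R)}.
\]
Thus $u=0$ on $\{\e\cdot x>R\}$ for large $R$. The coordinate reflections commute with $P$, so the same holds with $\e$ replaced by any vector in $\{\pm1\}^d$. Hence $u$ is finitely supported, and \eqref{eq:super} holds.
\end{proof}

From now until the end of Section~\ref{sec:exp} we assume $0<|E|<d$. Increasing $s$ if necessary, we also assume $d/3<s<s_d$. Then
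\begin{equation}\label{eq:srange}
1<\frac d{2s}<\frac32.
\end{equation}

\begin{proposition}[Rapid decay]\label{prop:rapid}
For every $N$, $|u(x)|\leq C_N(1+|x|)^{-N}$.
\end{proposition}

\begin{proof}
Let $h(\xi^0)=0$. Among the vectors $\pm2e_j$ and $\pm e_j\pm e_k$, $j\neq k$, call $\nu$ \emph{good} if $\nu\cdot\xi^0\notin2\pi\Z$.

The good vectors span $\R^d$. If $\sin\xi_j^0\neq0$ for some $j$, then $2e_j$ is good, and so is at least one of $e_j\pm e_k$ for each $k\neq j$. Otherwise $\xi^0\in\{0,\pi\}^d$, and both values occur because $|E|<d$. In that case $e_j+e_k$ and $e_j-e_k$ are both good whenever $\xi_j^0\neq\xi_k^0$. Consequently there is $c_0>0$ such that every $y$ satisfies $\nu\cdot y\geq c_0|y|$ for some good $\nu$.

Let $\chi$ be smooth and supported close to $\xi^0$, and let $\nu$ be good. Use the local coordinates $\theta=\nu\cdot\xi/2$ and $\xi'\in\nu^\perp$. On $\operatorname{supp}\chi$, the function $\sin\theta$ is bounded away from zero and has a constant sign, which we denote by $-\varsigma$. Moreover,
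\[
h=\alpha(\xi')\cos\theta+\beta(\xi').
\]
Here $\alpha=1$ for $\nu=2e_j$. For $\nu=e_j\pm e_k$,
\[
\alpha=2\cos\frac{\xi_j\mp\xi_k}2,\qquad\beta=\sum_{l\neq j,k}\cos\xi_l-E.
\]
In each case $(|\alpha|+|\beta|)^{-1}$ is locally integrable in $\xi'$. Indeed, $\alpha$ has only simple zeros, $\alpha$ and $\beta$ depend on different variables, and $\log|\beta|$ is locally integrable since $d\geq3$.

The multiplier
\[
G_\eps=\frac\chi{h+i\varsigma\eps\operatorname{sgn}\alpha}=\frac\chi{\alpha(\cos\theta-w)},\qquad w=-\frac\beta\alpha-\frac{i\varsigma\eps}{|\alpha|},
\]
satisfies \eqref{eq:G}. We claim that
\[
\Bigl|\int\frac{e^{in\theta}\chi}{\cos\theta-w}\,d\theta\Bigr|\leq\frac{C_Nn^{-N}}{1+|w|},\qquad n\geq1.
\]
For $|w|\geq2$, integrate by parts. For $|w|\leq2$, insert $(\cos\theta-w)^{-1}=-i\varsigma\int_0^\infty e^{i\varsigma t(\cos\theta-w)}dt$. The phase $n\theta+\varsigma t\cos\theta$ has derivative at least $c(n+t)$, so integration by parts again applies. Integrating the claim in $\xi'$, we find that the kernel of $G_\eps(D)$ is $O((\nu\cdot z)^{-N})$ at points $z$ with $\nu\cdot z$ large and positive, uniformly in $\eps$.

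Split $f$ at $|x|=cR$, with $c>0$ small compared with $c_0$. On the set $\{|y|>R,\ \nu\cdot y\geq c_0|y|\}$, use \eqref{eq:Glim} for the outer part of $f$ and the kernel bound for the inner part. Summing over the good vectors gives
\[
\|\chi(D)u\|_{\ell^{p'}(|y|>R)}\leq C\|f\|_{\ell^p(|x|>cR)}+C_NR^{-N}.
\]
The same estimate holds if $\chi$ is supported in $\{h\neq0\}$, since $\chi/h$ is then smooth. By a partition of unity, $M(R)=\|u\|_{\ell^{p'}(|y|>R)}$ satisfies
\[
M(R)\leq C\|V\|_{\ell^s(|x|>cR)}M(cR)+C_NR^{-N}.
\]
For large $R$ this implies $R^NM(R)\leq\frac12(cR)^NM(cR)+C_N$. Hence $R^NM(R)$ is bounded.
\end{proof}

\section{Estimates with linear weights}\label{sec:lin}

Fix $C_0\geq1$. Let $\eta\in\R^d$ and $L>0$ satisfy $0<\delta:=|\eta|\leq C_0$ and $\delta L\geq1$. The estimates in this section are uniform in $\eta$ and $L$. The operator $e^{\eta\cdot x}Pe^{-\eta\cdot x}$ has symbol $h_\eta(\xi)=h(\xi+i\eta)=A+iB$, where
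\[
A=\sum_j\cosh\eta_j\cos\xi_j-E,\qquad B=-\sum_j\sinh\eta_j\sin\xi_j.
\]
Set
\[
v=\nabla h_\eta=-\bigl(\sin(\xi_j+i\eta_j)\bigr)_{j=1}^d,\qquad\rho=(\delta^2+|\sin\xi|^2)^{1/2}.
\]
Since $|v|^2=\sum_j(\sin^2\xi_j+\sinh^2\eta_j)$, we have $\rho\leq|v|\leq C\rho$. We use the dual pair of norms
\[
\|w\|_\pm=\bigl\|(\rho/L)^{\pm1/2}\,\widehat w\bigr\|_{L^2(\T^d)}.
\]

\begin{lemma}[Cutoffs]\label{lem:cut}
For $a\in C_c^\infty(\R^d)$ and $a_L(x)=a(x/L)$,
\[
\|a_Lw\|_\pm\leq C_a\|w\|_\pm,\qquad\|[h_\eta(D),a_L]w\|_-\leq C_a\|w\|_+,
\]
where $C_a=C\int_{\R^d}|\widehat a(\theta)|(1+|\theta|)^3d\theta$.
\end{lemma}

\begin{proof}
Write $a_L$ as a superposition of the modulations $e^{i\theta\cdot x/L}$. The function $\rho$ is $1$-Lipschitz and $\rho\geq1/L$. Therefore $\rho(\xi+\theta/L)/\rho(\xi)$ lies between $(1+|\theta|)^{-1}$ and $1+|\theta|$. It follows that $|h_\eta(\xi+\theta/L)-h_\eta(\xi)|\leq CL^{-1}(1+|\theta|)^2\rho(\xi)$. These two bounds give the two estimates.
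\end{proof}

\begin{lemma}[A parametrix]\label{lem:par}
Let $M$ be the multiplier with symbol $\overline{h_\eta}/(|h_\eta|^2+\rho^2/L^2)$, and let $Q=1-h_\eta(D)M$. Then
\[
\|Mw\|_{p'}+\|Mw\|_++\|Qw\|_-\leq C\|w\|_p,\qquad\|Mw\|_{p'}\leq C\|w\|_-,\qquad\|Qw\|_{p'}\leq C\|w\|_+.
\]
\end{lemma}

\begin{proof}
For a unit vector $\omega$ and $t,\tau>0$, let $F_{t,\tau}=\{|A|\leq t,\ |\omega\cdot\sin\xi|\leq\tau\}$. We first show that there is $\gamma>0$ with
\begin{equation}\label{eq:cluster}
[\one_{F_{t,\tau}}]_s\leq Ct\tau^\gamma.
\end{equation}
At $(k,l)\in\R^2$, the Fourier transform of the joint distribution of $(A,\omega\cdot\sin\xi)$ has modulus
\[
\prod_j\Bigl|J_0\Bigl(\sqrt{k^2\cosh^2\eta_j+l^2\omega_j^2}\Bigr)\Bigr|\leq C(1+|k|)^{-5/4}(1+|l|)^{-1/4}.
\]
Here we used $d\geq3$ and $\max_j|\omega_j|\geq d^{-1/2}$. Majorizing a rectangle by a product of Fej\'er kernels gives
\[
|F_{t,\tau}|\leq Ct\tau\int_{|l|\leq1/\tau}|l|^{-1/4}dl\leq Ct\tau^{1/4}.
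\]
This bounds $[\one_{F_{t,\tau}}]_1$. For $s<s_1<s_d$, Lemma~\ref{lem:free} and \eqref{eq:dom} give $[\one_{F_{t,\tau}}]_{s_1}\leq Ct$, a bound which is trivial for $t\geq1$. Interpolation proves \eqref{eq:cluster}.

Put $n=(\rho/L)^{1/2}(|A|+\rho/L)^{-1}$. Decompose dyadically into the sets where $\rho\simeq\tau$ and $|A|+\tau/L\simeq t$. By \eqref{eq:cluster} with $\omega=e_1$,
\[
[n^2]_s\leq C\sum_{\tau\leq C}\ \sum_{t\geq\tau/L}\frac{\tau}{Lt^2}\,t\tau^\gamma\leq C.
\]
Thus $n(D)$ is bounded from $\ell^p$ to $\ell^2$ and from $\ell^2$ to $\ell^{p'}$. The symbols satisfy $(\rho/L)^{1/2}|M|+(\rho/L)^{-1/2}|Q|\leq Cn$. This proves all the bounds that involve $\|\cdot\|_\pm$.

Finally, $|B|+\rho/L\leq C\delta$, so
\[
\Bigl|M-\Re\frac1{A-i\delta}\Bigr|\leq\frac{C\delta}{A^2+\delta^2}+\frac{\one_{\{|h_\eta|\leq C\delta\}}}{|h_\eta|}.
\]
Lemma~\ref{lem:free} controls the real and imaginary parts of $(A-i\delta)^{-1}$. Take $\omega$ parallel to $(\sinh\eta_j)_j$. Then $\{|h_\eta|\leq t\}\subset F_{t,t/\delta}$, so the last term contributes at most $C\sum_{t\leq C\delta}(t/\delta)^\gamma\leq C$, the sum being dyadic. By \eqref{eq:dom}, $[M]_s\leq C$.
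\end{proof}

\section{A local maximum principle}\label{sec:max}

Let $\varphi$ be a real smooth function on $\R^d\setminus\{0\}$ with $\delta(x):=|\nabla\varphi(x)|>0$ and
\begin{equation}\label{eq:symb}
|\partial^\alpha\varphi(x)|\leq C_\alpha\delta(x)|x|^{1-|\alpha|},\qquad|x|\geq1,\quad\alpha\neq0.
\end{equation}
Set
\[
L(x)=\bigl(|x|/\delta(x)\bigr)^{1/2},\qquad\mu(x)=|x|\delta(x)=(\delta L)^2=(|x|/L)^2.
\]
Fix $\chi\in C_c^\infty(\{|x|<2\})$ with $0\leq\chi\leq1$ and $\chi=1$ on the unit ball. For $y\in\Z^d$ with $\mu(y)$ large, define
\[
\N(y)=\|\chi_ye^\varphi u\|_{p'}+\|\chi_ye^\varphi u\|_+,\qquad\chi_y(x)=\chi\Bigl(\frac{x-y}{L(y)}\Bigr),
\]
where $\|\cdot\|_+$ is formed with $\delta(y)$ and $L(y)$. If $\delta(y)\leq C_0$, then
\begin{equation}\label{eq:triv}
e^{\varphi(y)}|u(y)|\leq\N(y)\leq C\|\chi_ye^\varphi u\|_2.
\end{equation}

Given $y$, write $\eta=\nabla\varphi(y)$, $\delta=\delta(y)$, $L=L(y)$, $\mu=\mu(y)$, and $S=L^2\varphi''(y)$. The matrix $S$ is bounded, by \eqref{eq:symb}. We call $\varphi$ \emph{pseudoconvex at $y$ outside $\Omega\subset\T^d$} if $\delta\leq C_0$ and
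\begin{equation}\label{eq:pc}
Sv\cdot\bar v+C_0\delta^{-2}|h_\eta|^2\geq C_0^{-1}|v|^2\qquad\text{on }\T^d\setminus\Omega.
\end{equation}
If $\Omega$ is empty, we say that $\varphi$ is pseudoconvex at $y$.

\begin{proposition}[Local maximum principle]\label{prop:max}
There are $K,\mu_0,C_1$, depending only on $d,s,E,C_0$ and the constants in \eqref{eq:symb}, with the following property. Suppose that $\mu(y)\geq\mu_0$ and that $\varphi$ is pseudoconvex at $y$ outside $\Omega$. Then the ball $\mathcal B=\{|x-y|\leq3KL\}$ is contained in $\{|x-y|\leq|y|/4\}$, and
\begin{equation}\label{eq:max}
\N(y)\leq\Bigl(\frac14+C_1\|V\|_{\ell^s(\mathcal B)}\Bigr)\max_{z\in\mathcal B}\N(z)+C_1\|\one_\Omega(D)(bu)\|_+.
\end{equation}
Here $b$ is a smooth function, supported in $\{|x-y|\leq2KL\}$, with $|b|+\delta^{-1}|\nabla b|\leq C_1e^\varphi$.
\end{proposition}

\begin{proof}
We choose $K$ large and then $\mu_0$ large in terms of $K$. Constants written $C$ are independent of $K$. Translate $y$ to the origin and subtract $\varphi(y)$ from $\varphi$. Put
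\[
c_0=\frac1{2C_0},\qquad S'=S-c_0I,\qquad g(x)=\exp\frac{S'x\cdot x}{2L^2},\qquad q=\eta\cdot x+\log g,
\]
and let $P_q=e^qPe^{-q}=g\,h_\eta(D)g^{-1}$. By \eqref{eq:symb}, the functions $\delta(x)$ and $L(x)$ vary by a factor $1+O_K(\mu^{-1/2})$ on $\{|x|\leq10KL\}$. On the same ball,
\begin{equation}\label{eq:gap}
\varphi-q=\frac{c_0|x|^2}{2L^2}+O_K(\mu^{-1/2})
\end{equation}
in $C^\infty$, as a function of $x/L$.

\emph{Step 1: the $\ell^2$ estimate.} We show that every $w$ supported in $\{|x|\leq8KL\}$ satisfies
\begin{equation}\label{eq:L2}
\|w\|_+\leq C\|P_qw\|_-+C\|\one_\Omega(D)w\|_+.
\end{equation}
The coefficient of $w(x\pm e_j)$ in $P_qw(x)$ is
\[
\tfrac12e^{q(x)-q(x\pm e_j)}=\tfrac12e^{\mp\eta_j}\bigl(1\mp L^{-2}(S'x)_j\bigr)+O_K(L^{-2}),
\]
again in $C^\infty$ as a function of $x/L$. On the Fourier side, the main terms give, up to a multiplier of size $O(L^{-2})$, the first-order operator
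\[
\mathcal T=h_\eta-L^{-2}Z,\qquad Z=(S'v)\cdot\partial_\xi.
\]
Let $F=\rho^{-1/2}\widehat w$, and let $\|\cdot\|$ denote the $L^2(\T^d)$ norm. Then $\|w\|_+=L^{-1/2}\|\rho F\|$ and $\|F\|\leq\delta^{-1}\|\rho F\|$. Since $|Z\rho|\leq C\rho$, Lemma~\ref{lem:cut} gives
\begin{equation}\label{eq:TF}
L\|\mathcal TF\|\leq L^{1/2}\|P_qw\|_-+C_K\mu^{-1/2}\|\rho F\|.
\end{equation}
The same lemma, applied to $x_jw$, gives $\|\rho\nabla F\|\leq C_KL\|\rho F\|$.

We have
\[
[\mathcal T^*,\mathcal T]=2L^{-2}S'v\cdot\bar v+L^{-4}[Z^*,Z].
\]
The operator $[Z^*,Z]$ has first-order coefficients $O(\rho)$ and a bounded term of order zero. Since $\|\mathcal TF\|^2\geq\langle[\mathcal T^*,\mathcal T]F,F\rangle$,
\[
\int(S'v\cdot\bar v)|F|^2\leq L^2\|\mathcal TF\|^2+C_K\mu^{-1/2}\|\rho F\|^2.
\]
From $h_\eta F=\mathcal TF+L^{-2}ZF$ we also get
\[
\delta^{-1}\|h_\eta F\|\leq L\|\mathcal TF\|+C_K\mu^{-1/2}\|\rho F\|.
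\]
By \eqref{eq:pc}, $c_0\rho^2\leq S'v\cdot\bar v+C_0\delta^{-2}|h_\eta|^2+C\rho^2\one_\Omega$ everywhere. Integrate this against $|F|^2$, insert the last two estimates and \eqref{eq:TF}, and absorb the errors by taking $\mu_0$ large. This proves \eqref{eq:L2}.

\emph{Step 2: sources in $\ell^p$.} Let
\[
\chi^K=\chi\bigl(\cdot/(KL)\bigr),\qquad b=\chi^Ke^q,\qquad w=bu,\qquad\N_*=\max_{\mathcal B}\N.
\]
The stated bounds on $b$ follow from \eqref{eq:gap}. We have $P_qw=F_1+F_2$, where
\[
F_1=bf,\qquad F_2=e^q[P,\chi^K]u.
\]
H\"older's inequality gives $\|F_1\|_p\leq C_K\|V\|_{\ell^s(\mathcal B)}\N_*$. Set $w_1=\chi^{4K}gM(g^{-1}F_1)$. Then
\[
P_qw_1-F_1=-\chi^{4K}gQ(g^{-1}F_1)+g[h_\eta(D),\chi^{4K}]M(g^{-1}F_1).
\]
Both terms are supported in $\{|x|\leq9KL\}$, where $g^{\pm1}$ are smooth functions of $x/L$ with bounds depending on $K$. Lemmas~\ref{lem:cut} and \ref{lem:par} yield $\|w_1\|_++\|P_qw_1-F_1\|_-\leq C_K\|F_1\|_p$. Applying \eqref{eq:L2} to $w-w_1$, we obtain
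\begin{equation}\label{eq:mixed}
\|w\|_+\leq C_K\|V\|_{\ell^s(\mathcal B)}\N_*+C\|F_2\|_-+C\|\one_\Omega(D)w\|_+.
\end{equation}

\emph{Step 3: the cutoff error.} The term $F_2$ involves only the values of $u$ in $\{KL-1\leq|x|\leq2KL+1\}$. On this set choose a smooth partition of unity at scale $L$. It consists of $O(K^d)$ functions $a_i$, supported in balls of radius $L/2$ about lattice points $z_i\in\mathcal B$ with $|z_i|\geq(K-1)L$. Then
\[
F_2=\sum_ig\,[h_\eta(D),\chi^K]\bigl(a_ie^{\eta\cdot x-\varphi}\cdot\chi_{z_i}e^\varphi u\bigr).
\]
On $\{|x-z_i|\leq2L\}$, the functions $\log g$ and $\eta\cdot x-\varphi$ differ from their values at $z_i$ by functions of $x/L$ that are $O(K)$ in $C^\infty$. Lemma~\ref{lem:cut} and \eqref{eq:gap} therefore give
\begin{equation}\label{eq:F2}
\|F_2\|_-\leq Ce^{CK}\sum_ie^{q(z_i)-\varphi(z_i)}\N(z_i)\leq Ce^{CK-c_0K^2/2}\N_*.
\end{equation}

\emph{Step 4: conclusion.} Since $\chi_ye^\varphi u=\chi_ye^{\varphi-q}w$, we have $\|\chi_ye^\varphi u\|_+\leq C\|w\|_+$. The function $w_0=\chi_ye^{\eta\cdot x}u$ is pointwise comparable to $\chi_ye^\varphi u$ and satisfies $\|w_0\|_+\leq C\|w\|_+$. Moreover,
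\[
w_0=M(\chi_ye^{\eta\cdot x}f)+M[h_\eta(D),\chi_y]\bigl(\chi(\cdot/(3L))g^{-1}w\bigr)+Qw_0.
\]
By Lemmas~\ref{lem:cut} and \ref{lem:par}, it follows that
\[
\N(y)\leq C\|V\|_{\ell^s(\mathcal B)}\N_*+C\|w\|_+.
\]
Insert \eqref{eq:mixed} and \eqref{eq:F2}, and choose $K$ so that the contribution of $F_2$ is at most $\N_*/4$.
\end{proof}

Consider a radial weight with $\varphi'(r)=\delta>0$. With $\omega=y/|y|$,
\[
\eta=\delta\omega,\qquad S=I-(1+\theta)\,\omega\otimes\omega,\qquad\theta=-r\varphi''(r)/\varphi'(r).
\]
Let $\mathcal C=\{\xi\in\{0,\pi\}^d:h(\xi)=0\}$. This set is empty unless $\lambda$ is a threshold.

\begin{lemma}[Radial weights]\label{lem:radial}
For each $\theta_0\in[0,1)$ there are $\delta_0,C_0>0$ such that the following holds for $0<\delta\leq\delta_0$. If $0\leq\theta\leq\theta_0$, then \eqref{eq:pc} holds on $\T^d$. If $0\leq\theta\leq1$, it holds outside $\Omega=\{\xi:\operatorname{dist}(\xi,\mathcal C)\leq4\delta\}$.
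\end{lemma}

\begin{proof}
Let $c=\sum_j\omega_j^2\cos\xi_j\in[-1,1]$. Taylor expansion in $\delta$ gives
\[
\omega\cdot\Re v=B/\delta+O(\delta^2|\sin\xi|),\qquad\omega\cdot\Im v=-c\delta+O(\delta^3).
\]
Hence
\[
Sv\cdot\bar v\geq|\sin\xi|^2+\delta^2-(1+\theta)c^2\delta^2-4B^2/\delta^2-C\delta^2\rho^2.
\]
This proves \eqref{eq:pc} where $|\sin\xi|\geq2\delta$. Any other $\xi$ is within $4\delta$ of a point $\xi^0\in\{0,\pi\}^d$. If $\xi^0\notin\mathcal C$, then $|h_\eta(\xi)|$ is bounded below and \eqref{eq:pc} is immediate. This proves the second assertion.

If $\xi^0\in\mathcal C$, put $\sigma_j=\cos\xi_j^0$. Then $2A=c\delta^2-\sum_j\sigma_j\sin^2\xi_j+O(\delta^4)$, so $|\sin\xi|^2\geq|c|\delta^2-2|A|-C\delta^4$. Since $|c|+1-(1+\theta)c^2\geq1-\theta$,
\[
Sv\cdot\bar v\geq(1-\theta_0)\delta^2-2|A|-4B^2/\delta^2-C\delta^4.
\]
Now use $2|A|\leq\frac12(1-\theta_0)\delta^2+C_{\theta_0}A^2/\delta^2$ and $|v|\leq C\delta$.
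\end{proof}

\section{Threshold frequencies and subexponential decay}\label{sec:thr}

Proposition~\ref{prop:rapid} allows the weights $\varphi=m\log|x|$, for which $\theta=1$. The frequencies left out by Lemma~\ref{lem:radial} are close to $\mathcal C$, where $P$ is approximated by an ultrahyperbolic operator. We write $r=|x|$.

\begin{lemma}[An ultrahyperbolic inequality]\label{lem:ultra}
Let $\Box=\sum_j\sigma_j\partial_j^2$, where $\sigma_j=\pm1$ and both signs occur. For every $k\geq1$ there are $m_k$ and $C_k$ such that
\[
\|r^{m-2}\varpi U\|_{L^2(\R^d)}\leq C_k\|r^m\varpi\,\Box U\|_{L^2(\R^d)},\qquad\varpi=\min\{r/R,R/r\}^k,
\]
for all $m\geq m_k$, $R>0$, and $U\in C_c^\infty(\R^d\setminus\{0\})$.
\end{lemma}

\begin{proof}
Set
\[
Y=\sum_j\sigma_jx_j\partial_j,\qquad c=r^{-2}\sum_j\sigma_jx_j^2,\qquad\sigma=\sum_j\sigma_j.
\]
Then $|c|\leq1$ and $|\sigma|\leq d-2$. The operator $Y_0=Y+\sigma/2$ is antisymmetric, and
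\[
Yr=cr,\qquad Yc=2(1-c^2),\qquad[Y,\Box]=-2\Delta.
\]
For $\tau\geq4$ put $w=r^\tau U$ and $F=w/r$. A direct calculation gives
\[
r^{\tau+1}\Box U=(\mathcal A-2\tau Y_0)F,\qquad\mathcal A=r\Box r+\tau^2c.
\]
Since $\mathcal A$ is symmetric,
\[
\|r^{\tau+1}\Box U\|^2=\|\mathcal AF\|^2+4\tau^2\|Y_0F\|^2+2\tau\langle[Y,\mathcal A]F,F\rangle.
\]
Here $[Y,\mathcal A]=-2r\Delta r+cr\Box r+r\Box rc+2\tau^2(1-c^2)$. Integration by parts gives
\[
\langle[Y,\mathcal A]F,F\rangle=2\mathcal D+\int r^2(\Box c)|F|^2,\qquad
\mathcal D=\int\sum_j(1-c\sigma_j)|\partial_jw|^2+\tau^2\int(1-c^2)|F|^2,
\]
and $r^2\Box c$ is bounded.

We have $1-c\sigma_j\geq0$ and $\sum_j(1-c\sigma_j)x_j^2=(1-c^2)r^2$. Another integration by parts gives
\[
0\leq\int\sum_j(1-c\sigma_j)\Bigl|\partial_jw+\frac{\tau x_j}{r^2}w\Bigr|^2=\mathcal D-\tau\int\bigl(d-c\sigma-4(1-c^2)\bigr)|F|^2.
\]
Because both signs occur, $d-c\sigma\geq2$. Thus $(1+4/\tau)\mathcal D\geq2\tau\|F\|^2$, and $\mathcal D\geq\tau\|F\|^2$. For large $\tau$ we conclude that $\tau\|F\|+\tau\|Y_0F\|\leq C\|r^{\tau+1}\Box U\|$. Since $r^{\tau-1}YU=YF-(\tau-1)cF$, this gives
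\begin{equation}\label{eq:power}
\|r^{\tau-1}U\|+\|r^{\tau-1}YU\|\leq C\|r^{\tau+1}\Box U\|,
\end{equation}
with $C$ independent of $\tau$.

To insert $\varpi$, choose a partition $\sum_i\vartheta_i(t)^2=1$ of $\R$ with bounded overlap, supports of length at most $2J$, and first and second derivatives $O(1/J)$. Let
\[
\psi(t)=-k\bigl(k^2J^4+(t-\log R)^2\bigr)^{1/2}.
\]
Then $|\psi'|\leq k$ and $|\psi''|\leq J^{-2}$. On the support of $\vartheta_i(\log r)$, the weight $e^{\psi(\log r)}$ is therefore within an absolute factor of a multiple of $r^{k_i}$, for some $|k_i|\leq k$. Apply \eqref{eq:power} to $\vartheta_i(\log r)U$ with $\tau=m-1+k_i$, and sum the squares. The commutators satisfy
\[
|[\Box,\vartheta_i(\log r)]U|\leq CJ^{-1}r^{-2}(|YU|+|U|),
\]
so they are absorbed when $J=J(d)$ is large. Finally, $e^{\psi(\log r)}$ is comparable to $\varpi$, with constants depending only on $k$ and $J$.
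\end{proof}

\begin{proposition}[Subexponential decay]\label{prop:sub}
There are $\kappa\in(0,1)$ and $c>0$ such that $|u(x)|\leq Ce^{-c|x|^\kappa}$.
\end{proposition}

\begin{proof}
We take $\kappa$ small in terms of $d$ and $s$, and then $m$ large. Let $\varphi=m\log r$. Then $\delta=m/r$, $L=r/\sqrt m$, $\mu=m$, and \eqref{eq:symb} holds uniformly in $m$. By Proposition~\ref{prop:rapid} and \eqref{eq:triv}, $\N(y)\to0$ at infinity. Hence $X=\max_{|y|\geq m^2}\N(y)$ is attained at some point $y$. Let $R=|y|$. We claim that
\begin{equation}\label{eq:claim}
R\geq m^{1/\kappa}\quad\Longrightarrow\quad X=0.
\end{equation}
Given this, \eqref{eq:triv} shows that $|x|^m|u(x)|\leq X\leq C(2m^{1/\kappa})^m$ for $|x|\geq m^2$. The choice $m=(|x|/2e)^\kappa$ then proves the proposition.

Assume that $R\geq m^{1/\kappa}$. For large $m$, Proposition~\ref{prop:max} applies at $y$ with $C_1\|V\|_{\ell^s(\mathcal B)}\leq1/4$ and with the set $\Omega$ from Lemma~\ref{lem:radial}. If $\mathcal C$ is empty, \eqref{eq:claim} follows at once. In general, $\rho\leq5\delta$ on $\Omega$. So it suffices to find $\gamma>0$ such that, for each $\xi^0\in\mathcal C$,
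\begin{equation}\label{eq:low}
(\delta/L)^{1/2}\|\one_{\Omega_0}(D)(bu)\|_2\leq CR^{-\gamma}X,\qquad\Omega_0=\{|\xi-\xi^0|\leq4\delta\},
\end{equation}
with $C$ independent of $m$ and $R$.

Let $T=R^{1-3\kappa}$, so that $T\delta\leq R^{-2\kappa}$ and $T\ll L$. Fix $\psi\in C_c^\infty(\{|x|<1\})$ with integral one, let $\psi_T=T^{-d}\psi(\cdot/T)$, and define
\[
U(x)=\sum_{n\in\Z^d}\psi_T(x-n)e^{-i\xi^0\cdot n}u(n),\qquad x\in\R^d.
\]
For $t\in[0,1]^d$, let $\Psi_t$ be convolution on $\Z^d$ with $\psi_T(n+t)e^{i\xi^0\cdot n}$. Its symbol equals $1+O(T^{-1}+T\delta)$ on $\Omega_0$, and $|\Psi_tu(x)|=|U(x+t)|$. The bound on $\nabla b$ gives
\[
\|\one_{\Omega_0}(D)(bu)\|_2\leq2\|\Psi_t(bu)\|_2\leq2\|b\Psi_tu\|_2+CT\delta\|e^\varphi u\|_{\ell^2(\mathcal B)}.
\]
Since $\rho\geq\delta$, we have $(\delta/L)^{1/2}\|e^\varphi u\|_{\ell^2(\mathcal B)}\leq CX$. Also $(\delta/L)^{1/2}\leq m/R$. Averaging in $t$, we find that the left side of \eqref{eq:low} is at most
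\begin{equation}\label{eq:low2}
CmR\,\|r^{m-2}U\|_{L^2(R/2\leq r\leq2R)}+CR^{-2\kappa}X.
\end{equation}

Let $\sigma_j=\cos\xi_j^0$. Then $\sum_j\sigma_j=E$, so both signs occur. We have $2e^{-i\xi^0\cdot x}Pe^{i\xi^0\cdot x}=\sum_j\sigma_j\Delta_j$, where $\Delta_j$ is the centered second difference in $x_j$. Moreover, $(\partial_j^2-\Delta_j)\psi_T=O(T^{-d-4})$. Writing $\mathcal M w(x)=T^{-d}\sum_{|n-x|\leq2T}|w(n)|$, we obtain
\[
|\Box U|\leq C\mathcal Mf+CT^{-4}\mathcal Mu,\qquad|U|+|\nabla U|\leq C\mathcal Mu.
\]
The operator $\mathcal M$ is bounded from $\ell^2$ to $L^2$, and its norm from $\ell^p$ to $L^2$ is $O(T^{-d/(2s)})$.

Let $\vartheta$ be a smooth cutoff with bounded derivatives, supported in $\{2R^{1-\kappa}\leq r\leq R^{1+\kappa}/2\}$ and equal to one on $\{4R^{1-\kappa}\leq r\leq R^{1+\kappa}/4\}$. On its support $mT/r\leq R^{-\kappa}$, so $r^m$ changes by a bounded factor over distances $2T$. Apply Lemma~\ref{lem:ultra} to $\vartheta U$ with $k=4/\kappa$. On the support of $\nabla\vartheta$ we have $\varpi\leq CR^{-4}\leq CT^{-4}$. With $\mathcal R=\{R^{1-\kappa}\leq r\leq R^{1+\kappa}\}$, it follows that
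\begin{align*}
\|r^{m-2}U\|_{L^2(R/2\leq r\leq2R)}
&\leq CT^{-d/(2s)}\|r^mf\|_{\ell^p(\mathcal R)}+CT^{-4}\|r^mu\|_{\ell^2(\mathcal R)}\\
&\leq C\bigl(T^{-d/(2s)}\|V\|_s+T^{-4}R^{(1+\kappa)d/(2s)}\bigr)\|r^mu\|_{\ell^{p'}(\mathcal R)}.
\end{align*}
The set $\mathcal R$ is covered by $O(m^{d/2}\log R)$ balls $\{|x-z|\leq L(z)\}$ with $|z|\geq m^2$. Hence the last norm is at most $Cm^{d/2}(\log R)X$. By $m\leq R^\kappa$ and \eqref{eq:srange}, the first term in \eqref{eq:low2} is at most
\[
CR^{C_d\kappa}\bigl(R^{1-d/(2s)}+R^{-3/2}\bigr)X.
\]
Since $d/(2s)>1$, this proves \eqref{eq:low} when $\kappa$ is small.
\end{proof}

\section{Exponential decay and uniqueness}\label{sec:exp}

\begin{proposition}[Exponential decay]\label{prop:exp}
There is $\delta_0>0$ such that $|u(x)|\leq Ce^{-\delta_0|x|}$.
\end{proposition}

\begin{proof}
Let $\theta_0=1-\kappa/2$, and let $\delta_0$ be given by Lemma~\ref{lem:radial}. For $n\geq1$ put
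\[
\varphi_n(x)=\delta_0\int_0^{|x|}(1+t/n)^{-\theta_0}dt.
\]
These weights satisfy \eqref{eq:symb} uniformly in $n$ and have $0\leq\theta\leq\theta_0$. They are therefore pseudoconvex, uniformly in $n$. Moreover, $\mu(x)\geq\delta_0|x|(1+|x|)^{-\theta_0}\to\infty$. By Proposition~\ref{prop:max} there is $R_0$, independent of $n$, such that
\[
\N(y)\leq\tfrac12\sup_{|z|\geq R_0/2}\N(z)\qquad\text{for }|y|\geq R_0.
\]
The supremum is finite by Proposition~\ref{prop:sub}, because $\varphi_n\leq C_n|x|^{\kappa/2}$. It therefore equals the supremum over $R_0/2\leq|z|\leq R_0$, which is bounded independently of $n$. Let $n\to\infty$ in \eqref{eq:triv}.
\end{proof}

The following observation allows the rate of decay to increase without bound.

\begin{lemma}[Vertices of a cube]\label{lem:vertex}
Let $a>0$ and $\eta=a\e$. If $h_\eta(\xi)=0$, then $v(\xi)$ is not a complex multiple of a vector with nonnegative entries.
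\end{lemma}

\begin{proof}
The map $t\mapsto\sin(t+ia)=\cosh a\sin t+i\sinh a\cos t$ is a bijection from $\T$ onto an ellipse centered at the origin. Each ray from the origin meets this ellipse once. If $v$ were such a multiple, its entries, which are nonzero, would all have the same argument. Hence $\xi_1=\dots=\xi_d$. Then $\cos(\xi_1+ia)=E/d\in(-1,1)$, which is impossible for $a>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
By Proposition~\ref{prop:center} we may assume $E\neq0$. Let $|x|_1=\sum_j|x_j|$ and
\[
a=\sup\{a'\geq0:e^{a'|x|_1}u\in\ell^\infty\}.
\]
Proposition~\ref{prop:exp} gives $a>0$. By \eqref{eq:super}, it suffices to show that $a=\infty$. Suppose that $a<\infty$.

By Lemma~\ref{lem:vertex} and compactness, there are $c>0$, a neighborhood $\mathcal U$ of $a\e$, and an open cone $\Gamma\supset[0,\infty)^d\setminus\{0\}$ such that
\[
|v|^2-|\omega\cdot v|^2+|h_\eta|^2\geq2c
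\]
for all $\xi\in\T^d$, $\eta\in\mathcal U$, and unit vectors $\omega\in\Gamma$. Hence there is $\theta_0\in(0,1)$ such that, for the same $\xi,\eta,\omega$,
\begin{equation}\label{eq:vertex}
|v|^2-(1+\theta)|\omega\cdot v|^2+|h_\eta|^2\geq c,\qquad0\leq\theta\leq\theta_0.
\end{equation}
There is also $c'>0$ such that $\e\cdot x\leq|x|_1-c'|x|$ outside $\Gamma$.

Fix a small $\eps>0$, let $\eps_1=\eps/(2\sqrt d)$, and define
\[
\varphi_n(x)=(a-\eps_1)\,\e\cdot x+\psi_n(|x|),\qquad\psi_n(r)=\frac{\eps_1r}2+\eps\int_0^r(1+t/n)^{-\theta_0}dt.
\]
We have $\eps_1/2\leq\psi_n'\leq2\eps$. For small $\eps$, therefore, $\nabla\varphi_n\in\mathcal U$, the slope $\delta$ is bounded above and below, and \eqref{eq:symb} holds uniformly in $n$. At a point $y=r\omega$,
\[
S=\frac{\psi_n'}\delta\bigl(I-(1+\theta)\,\omega\otimes\omega\bigr),\qquad\theta=-\frac{r\psi_n''}{\psi_n'}\in[0,\theta_0].
\]
By \eqref{eq:vertex}, $\varphi_n$ is pseudoconvex at every $y\in\Gamma$, uniformly in $n$. Proposition~\ref{prop:max} gives $R_0$, independent of $n$, such that
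\[
\N(y)\leq\tfrac12\sup_{|z|\geq R_0/2}\N(z)\qquad\text{for }y\in\Gamma,\ |y|\geq R_0.
\]

For each $n$ the supremum is finite, since $\varphi_n\leq(a-\eps_1/2)|x|_1+o(|x|)$. If $\eps$ is small compared with $ac'$, then $\varphi_n\leq(a-\eps_1)|x|_1$ outside $\Gamma$. As $L(y)=O(|y|^{1/2})$, it follows from \eqref{eq:triv} that $\N(y)$ is bounded for $y\notin\Gamma$, uniformly in $n$. The same is true for $R_0/2\leq|y|\leq R_0$. Thus the supremum is bounded uniformly in $n$.

Letting $n\to\infty$ and using $\eps|x|\geq2\eps_1\e\cdot x$, we find that $e^{(a+\eps_1)\e\cdot x}u$ is bounded. By reflection, the same holds with $\e$ replaced by any vector in $\{\pm1\}^d$. Hence $e^{(a+\eps_1)|x|_1}u$ is bounded, which contradicts the definition of $a$.
\end{proof}

\section{Necessary conditions and sharpness}\label{sec:sharp}

The examples are of Ionescu--Jerison type \cite{IJ,FS}. Cuenin \cite{Cu} gave anisotropic examples of this kind with complex potentials, also on the lattice. We use the scales of the Knapp examples in \cite{Ch}, and choose a rational frequency to make the potential real.

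\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
In each case we choose $\xi^0\in2\pi\mathbb Q^d$ with $h(\xi^0)=0$. We also choose linear coordinates $l_1,\dots,l_d$ in the variable $y=\xi-\xi^0$, with weights $\kappa_i\in\{1,\frac12,\frac13\}$.

\emph{The energy $2d$.} Take $\xi^0=(\pi/2,\dots,\pi/2)$, so that $h=-\sum_jy_j+O(|y|^3)$. Give $\sum_jy_j$ weight $1$, and give $y_1,\dots,y_{d-1}$ weight $1/3$.

\emph{The energy $2d-1$.} Take $\xi^0=(\pi/2,\dots,\pi/2,\pi/3)$, so that
\[
h=-\Bigl(\sum_{j<d}y_j+\frac{\sqrt3}2y_d\Bigr)-\frac14y_d^2+O(|y|^3).
\]
Give the linear term weight $1$, give $y_d$ weight $1/2$, and give $y_1,\dots,y_{d-2}$ weight $1/3$.

\emph{The thresholds.} Take $\xi^0\in\{0,\pi\}^d$ with $h(\xi^0)=0$, so that $h=O(|y|^2)$. Give every $y_j$ weight $1/2$.

In all three cases $\sum_i\kappa_i=a$, and every monomial in the Taylor series of $h$ has weight at least one. Let $z_i(x)$ be the dual coordinates, defined by $x\cdot y=\sum_iz_i(x)l_i(y)$. For $R\geq1$ put
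\[
\varrho=\Bigl(R^2+\sum_iz_i^{2/\kappa_i}\Bigr)^{1/2},\qquad F=\varrho^{-d}.
\]
Uniformly in $R$, we have $|\partial_z^\alpha F|\leq C_\alpha\varrho^{-\sum\kappa_i\alpha_i}F$, and $\varrho$ changes by a bounded factor over unit distances. Taylor's formula with a third-order remainder gives
\[
|h(\xi^0+D)F|\leq CF/\varrho.
\]

The phase $\xi^0\cdot x$ takes finitely many values modulo $2\pi$ on $\Z^d$. We can therefore choose $t_0$ such that $|\cos(\xi^0\cdot x+t_0)|$ is bounded below. Set
\[
u=\cos(\xi^0\cdot x+t_0)F\in\ell^2,\qquad V=2Pu/u.
\]
Then $V$ is real and $(H_0+V)u=\lambda u$. Since $Pu=\Re\bigl(e^{i(\xi^0\cdot x+t_0)}h(\xi^0+D)F\bigr)$, we have $|V|\leq C/\varrho$. The number of lattice points with $\varrho\leq t$ is $O(t^a)$, and $\varrho\geq R$. Hence $\|V\|_s^s\leq CR^{a-s}$ for $s>a$, and this tends to zero as $R\to\infty$.

The last assertion of the theorem follows from the example at $\lambda=2d$ and Theorem~\ref{thm:eig}.
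\end{proof}

\end{document}
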